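\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PR}[1]{\mathbb{P}\left\{#1\right\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Bin}{\mathrm{Bin}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{ques}{Question}
\newtheorem{remark}{Remark}

\title{\textbf{It works out exactly: the list-decoding radius of a randomly folded linear code}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the list-decoding radius of a random folding of an arbitrary linear code of constant relative distance, over any finite field. Let $\theta$ be the fraction of \emph{random erasures} that the code can correct. If the coordinates are grouped at random into blocks of a large enough constant size, then with high probability the fraction of \emph{adversarial errors} that can be corrected with list size $L$ is
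\[ \frac{L}{L+1}\,\theta\;\pm\;\eps . \]
The block size does not depend on the field or on the length. The theorem and its proof have the following consequences.
\begin{enumerate}
\item Random folding takes such a code to list-decoding capacity if and only if the code achieves capacity on the erasure channel. When it does, the list size is optimal. This applies to every linear MDS code, and it settles the folding question of Rudra and Wootters for linear codes.
\item Every such code folds to a subspace design code, with the optimal parameter $1-\theta$.
\item Random invertible maps on the blocks give capacity over the \emph{original} alphabet. Every binary linear code of constant distance that achieves erasure capacity is one random local operation away from the Gilbert--Varshamov bound and from list-decoding capacity with list size $O(1/\eps)$.
\end{enumerate}
The proofs use no algebraic structure beyond linearity, which we show cannot be dropped. They rest on a comparison inequality, which says that random erasures are the worst case among a large class of random linear constraints.
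\end{abstract}

\section{Introduction}

An error correcting code $\cC\subseteq\Sigma^n$ is measured by two competing numbers. One is its \emph{rate} $R=\log_{|\Sigma|}|\cC|/n$. The other is the fraction $\rho$ of corrupted symbols that it can survive. Many of the best codes are obtained by applying a simple operation to a code $\cC_0$ that is already available. This paper is about \emph{folding}, which splits the coordinates of $\cC_0$ into blocks of size $t$ and regards each block as one symbol. Folding changes neither the codewords nor the rate. It changes only the way errors are counted.

\paragraph{List decoding.}
A code is $(\rho,L)$-list-decodable if every Hamming ball of relative radius $\rho$ contains at most $L$ codewords. Over large alphabets, the best possible radius, or \emph{capacity}, is $1-R$. For a fixed list size, the generalized Singleton bound~\cite{ST} gives the finer limit
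\begin{equation}\label{eq:gsb}
\rho\le \frac{L}{L+1}(1-R)+o(1).
\end{equation}
Guruswami and Rudra~\cite{GR08} reached capacity by folding Reed--Solomon codes. Chen and Zhang~\cite{CZ} proved that these folded codes approach~\eqref{eq:gsb}. Both proofs need the codewords to be polynomials and the blocks to be geometric progressions.

\paragraph{Why does folding help?}
There is an explanation, already offered in~\cite{GR08}, that mentions no algebra: with larger symbols, the adversary has fewer error patterns to choose from. Rudra and Wootters~\cite{RW15} asked whether this explanation can be turned into a proof that applies to every code with good distance. Their question belongs to a wider program, begun in~\cite{RW14}, of finding out how little structure a code needs in order to be list-decodable.

Much has been learned since about particular families. Reed--Solomon codes with random evaluation points approach~\eqref{eq:gsb}~\cite{BGM,AGL}. Over prime fields, every Reed--Solomon code has polynomial-size lists up to capacity~\cite{BCPZZ,Jer}. Random puncturings of low-bias codes behave like random linear codes~\cite{GM}. Expander-based codes, which encode with a carefully chosen inner code before permuting and folding, also approach~\eqref{eq:gsb}~\cite{JMST}. On the other hand, distance and linearity do not suffice by themselves. Reed--Solomon codes in small characteristic can have superpolynomial lists well below capacity~\cite{AGG,Zhu}. None of these results says what folding alone does to a general code.

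\subsection{Our contributions and applications}

Our results are stated in terms of one parameter. Erase each coordinate of a linear code $\cC_0$ independently with probability $p$. The \emph{erasure threshold} $\theta=\theta(\cC_0)$ is the value of $p$ at which the codeword can be recovered with probability $1/2$. Always $\theta\le 1-R+o(1)$. A family of codes with constant relative distance achieves capacity on the erasure channel exactly when $\theta\to1-R$.

\subsubsection{The radius of a random folding.}

Rudra and Wootters~\cite{RW15} analyzed a variant of folding in which the blocks are drawn independently and may overlap. For a code of constant distance over an alphabet of size $q>1/\eps^2$, they obtained radius $1-O(\eps)$ with $t=O(\log(1/\eps))$, provided that the rate is $O\big(\eps/(t\log q\,\log^5(1/\eps))\big)$. They left open the case of a true partition. Their Question~2 asks whether rate $O(\eps)$ is enough. We consider the sharpest form of this question.

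\begin{ques}\label{q:radius}
What is the list-decoding radius of a random folding of $\cC_0$? Which codes does folding take all the way to capacity?
\end{ques}

\paragraph{Our results.}
We answer Question~\ref{q:radius} for all linear codes of constant distance. With list size $L$, the radius is $\frac{L}{L+1}\theta\pm\eps$ (Theorem~\ref{thm:radius}). For relative distance $\delta$, the folding parameter is $t=O\big((L+\log\frac1{\eps\delta})/(\eps\delta)^2\big)$, whatever the field. Thus folding reaches capacity if and only if $\cC_0$ achieves erasure capacity, and in that case it also reaches~\eqref{eq:gsb} (Corollary~\ref{cor:iff}).

If only the rate and the distance are known, the guaranteed radius is
\[ \frac{\delta}{R+\delta}-\eps \]
with list size $O(1/\eps)$, and this is best possible (Corollary~\ref{cor:rd}). For MDS codes it equals $1-R-\eps$. For low rates it answers Question~2 of~\cite{RW15} for linear codes, with no logarithmic loss in the rate. The theorem of~\cite{RW15} uses a smaller $t$ and allows nonlinear codes. Our conclusion is false for nonlinear codes: there are some for which no folding passes the Johnson bound (Proposition~\ref{prop:nonlinear}).

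\subsubsection{Subspace designs.}

The best combinatorial results on folded Reed--Solomon codes go through the \emph{subspace design} property, which Guruswami and Kopparty~\cite{GK} established using Wronskians. It implies optimal list sizes~\cite{CZ}, the local properties of random linear codes over large fields~\cite{BCDZ}, and proximity gaps~\cite{GG}.

\begin{ques}\label{q:design}
Does the subspace design property come from the polynomials, or from the folding?
\end{ques}

\paragraph{Our results.}
Folding is enough. A random folding of any linear code of constant distance is a subspace design code with parameter $1-\theta+\eps$, and $1-\theta$ cannot be improved (Theorem~\ref{thm:design}). Here the block size also grows with $\log q$.

\subsubsection{Keeping the original alphabet.}

Folding enlarges the alphabet. For binary codes the capacity is $1-H_2(\rho)$, and one would like to reach it by an operation that keeps the code binary. Concatenation with independent random inner codes is known to give the Gilbert--Varshamov bound for Reed--Solomon outer codes~\cite{Tho}, and capacity for folded Reed--Solomon outer codes~\cite{GR10}.

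\begin{ques}\label{q:small}
Which codes reach list-decoding capacity over their own alphabet after a random local operation?
\end{ques}

\paragraph{Our results.}
Erasure capacity is again sufficient. We fold at random, apply a random invertible linear map to each block, and unfold. The resulting code has the same length, rate and alphabet as $\cC_0$. If $\theta\ge H_q(\rho)+\eps$, then it has relative distance greater than $\rho$ and is $(\rho,O(1/\eps))$-list-decodable (Theorem~\ref{thm:mix} and Corollary~\ref{cor:small}). Pernice, Sprumont and Wootters~\cite{PSW} showed how to pass from list-decoding capacity to capacity for random noise. Our results go in the opposite direction, at the price of a random operation.

\subsubsection{Techniques}

We describe a bad list by linear constraints on a tuple of codewords, one constraint for each block. This is the language of Levi, Mosheiff and Shagrithaya~\cite{LMS}, and our notion of a \emph{thin} pattern is a form of their threshold condition. The main step compares any thin pattern with the erasure channel, for an arbitrary linear code. Its proof replaces one coordinate at a time, which is a standard way of comparing product channels~\cite{PW}.

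The reduction from lists to thin patterns uses two known ideas: the minimal sub-list of~\cite{GLSTW,AGL} and the partition by a flag of~\cite{CZ}. The passage to small alphabets combines random inner maps~\cite{Tho,GR10} with the description of random linear codes by entropy in~\cite{MRRSW}.

\begin{remark}
Our results are combinatorial and the operations are random. We give no efficient decoder. In particular, polynomial-time list decoding of binary codes up to capacity, which is part of Problem~1 of~\cite{RW15}, remains open. See~\cite{Sil} for a subexponential-time algorithm.
\end{remark}

\subsection{Organization}

Section~\ref{sec:setup} fixes definitions. Section~\ref{sec:tech} proves the comparison inequality and the transfer theorem on which the other results rely. Section~\ref{sec:gen} proves the three main theorems, and Section~\ref{sec:app} draws their consequences. Section~\ref{sec:open} lists open questions. Two standard arguments are given in the appendices.

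\section{Set-up}\label{sec:setup}

Unless we say otherwise, $\cC_0\subseteq\F_q^{n_0}$ is a nonzero linear code of rate $R$ and relative distance at least $\delta>0$. We write $H_q$ for the $q$-ary entropy function, and $x_+=\max(x,0)$.

\begin{definition}
A code $\cC\subseteq\Sigma^n$ is \emph{$(\rho,L)$-average-radius list-decodable} if, for every $z\in\Sigma^n$ and every $L+1$ distinct codewords, the average relative Hamming distance from these codewords to $z$ is greater than $\rho$.
\end{definition}

Such a code is $(\rho,L)$-list-decodable. We study two random operations. Let $n_0=nt$.
\begin{enumerate}
\item \emph{Random $t$-wise folding.} Choose $\pi:[n_0]\to[n]$ uniformly among the maps whose fibers all have size $t$. The fibers are the \emph{blocks}. The folded code $\cC\subseteq(\F_q^t)^n$ consists of the words $(c|_{\pi^{-1}(1)},\dots,c|_{\pi^{-1}(n)})$ with $c\in\cC_0$.
\item \emph{Random $t$-wise mixing.} Fold as above, and choose independent uniform matrices $M_1,\dots,M_n\in GL_t(\F_q)$. The mixed code is
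\[ \cC'=\{(M_1c_1,\dots,M_nc_n): c\in\cC\}, \]
viewed as a code of length $n_0$ over $\F_q$.
\end{enumerate}
Both operations preserve the rate. If $t$ does not divide $n_0$, we first append fewer than $t$ zero coordinates.

\paragraph{Erasures.}
For $E\subseteq[n_0]$, let $\kappa(E)$ be the dimension of the space of codewords supported in $E$. The erasure pattern $E$ can be corrected exactly when $\kappa(E)=0$. Let $E_p$ contain each coordinate independently with probability $p$, and put
\[ P(p)=\PR{\kappa(E_p)>0}. \]
This is a nondecreasing polynomial on $[0,1]$ with $P(0)=0$ and $P(1)=1$, so it is strictly increasing.

\begin{definition}
The \emph{erasure threshold} $\theta=\theta(\cC_0)$ is the solution of $P(\theta)=1/2$.
\end{definition}

Appending zero coordinates does not change $\theta$. It is well known that large distance makes the threshold sharp~\cite{TZ}. Appendix~\ref{app:erasure} proves the following version.

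\begin{lemma}\label{lem:sharp}
Let $0<\eps<1$ and $\eta=\eps\delta$.
\begin{itemize}
\item[(a)] If $\eps<\theta$ and $\eta^2n_0\ge16$, then $P(\theta-\eps)\le 2e^{-\eta^2n_0/8}$.
\item[(b)] If $\theta+\eps\le1$, then $\PR{\kappa(E_{\theta+\eps})\le\eta n_0/4}\le e^{-\eta^2n_0/8}$.
\item[(c)] $\displaystyle \frac{\delta}{R+\delta}-\frac1{\delta n_0}\le\theta\le 1-R+\frac1{n_0}$.
\end{itemize}
\end{lemma}

\paragraph{Patterns.}
We view a tuple $X\in\cC_0^b$ as an $n_0\times b$ matrix whose columns are codewords. Given a folding, $X_j$ denotes the $t\times b$ submatrix on block $j$.

\begin{definition}\label{def:thin}
A \emph{pattern} of width $b$ is a sequence $\mathbf V=(V_1,\dots,V_n)$ of subspaces of $\F_q^b$. Its space of \emph{solutions} in the folded code $\cC$ is
\[ \Sol(\cC,\mathbf V)=\{X\in\cC_0^b:\text{ for each $j$, every row of $X_j$ lies in $V_j$}\}. \]
The pattern is \emph{$p$-thin} if
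\[ \frac1n\sum_{j=1}^n\dim(U\cap V_j)\le p\dim U\qquad\text{for every subspace }U\subseteq\F_q^b . \]
\end{definition}

Thinness does not depend on the code or on the folding. We use the notation $\Sol(\cC_0,\mathbf Z)$ in the same way for the unfolded code, with one subspace $Z_i$ for each coordinate.

\section{Overview of Our Techniques}\label{sec:tech}

A pattern of width one is just an erasure pattern. Block $j$ is erased when $V_j=\F_q$, and the pattern is $p$-thin when at most a $p$ fraction of the blocks are erased. We will see that a bad list gives a nonzero solution to a thin pattern of larger width. We rule out such solutions in two steps.

\paragraph{Erasures are the worst case.}
Fix a pattern before choosing the folding. Each coordinate then receives the subspace of a random block, almost independently of the other coordinates. The next lemma shows that such constraints are at least as effective as an erasure channel. It holds for every linear code and loses nothing.

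\begin{lemma}[Comparison]\label{lem:compare}
Let $Z$ be a random subspace of $\F_q^b$ such that $\EE\dim(U\cap Z)\le p\dim U$ for every subspace $U$. Let $\mathbf Z=(Z_1,\dots,Z_{n_0})$ consist of independent copies of $Z$. Then
\[ \EE\dim\Sol(\cC_0,\mathbf Z)\le b\cdot\EE\,\kappa(E_p). \]
\end{lemma}

\begin{proof}
Let $Z^*$ equal $\F_q^b$ with probability $p$, and $\{0\}$ otherwise. Then $\EE\dim(U\cap Z^*)=p\dim U$ for every $U$. We replace $Z_1,\dots,Z_{n_0}$ by independent copies of $Z^*$, one at a time, and show that the expected dimension never decreases.

Consider step $i$, and condition on the subspaces at all other coordinates. Let $\mathcal S$ be the space of matrices $X\in\cC_0^b$ that satisfy those other constraints. Let $U\subseteq\F_q^b$ be the image of $\mathcal S$ under the map that sends $X$ to its $i$th row. If coordinate $i$ receives the subspace $V$, then by rank--nullity the solution space has dimension
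\[ \dim\mathcal S-\dim U+\dim(U\cap V). \]
Neither $\mathcal S$ nor $U$ depends on $V$. By hypothesis, the expectation of this quantity for $V=Z$ is at most its expectation for $V=Z^*$.

After all the replacements, the solutions are the $b$-tuples of codewords supported in a set distributed as $E_p$. They form a space of dimension $b\,\kappa(E_p)$.
\end{proof}

\paragraph{Folding leaves few patterns.}
Below the threshold, the bound in Lemma~\ref{lem:compare} is exponentially small in $n_0=nt$. The number of relevant patterns is exponential only in $n$. For a large constant $t$ we can therefore take a union bound. This is the intuition of~\cite{GR08,RW15}, used literally. Put
\begin{equation}\label{eq:t0}
t_0(B,\eps,\delta)=\frac{300}{(\eps\delta)^2}\left(B+\ln\frac1{\eps\delta}\right).
\end{equation}

\begin{theorem}[Transfer]\label{thm:transfer}
Let $0<\eps<\theta$ and $B\ge1$. Let $\cP$ be a fixed family of at most $2e^{Bn}$ patterns, each $(\theta-\eps)$-thin and of width at most $B$. Let $\cC$ be a random $t$-wise folding of $\cC_0$, with $t\ge t_0(B,\eps,\delta)$. Then, with probability at least $1-e^{-\eps^2\delta^2n_0/16}$, we have $\Sol(\cC,\mathbf V)=\{0\}$ for every $\mathbf V\in\cP$.
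\end{theorem}

\begin{proof}
Write $\eta=\eps\delta$ and $p=\theta-\eps$, and fix $\mathbf V\in\cP$. Suppose first that $\pi:[n_0]\to[n]$ is a uniformly random map, and set $Z_i=V_{\pi(i)}$. These subspaces are independent, and thinness is the hypothesis of Lemma~\ref{lem:compare}. Markov's inequality and Lemma~\ref{lem:sharp}(a) give
\[ \PR{\Sol(\cC_0,\mathbf Z)\ne\{0\}}\le B\cdot\EE\,\kappa(E_p)\le Bn_0P(p)\le 2Bn_0\,e^{-\eta^2n_0/8}. \]

A random folding is a random map conditioned on all fibers having size $t$. Since $n_0!\ge(n_0/e)^{n_0}$ and $t!\le e\sqrt t\,(t/e)^t$, this event has probability
\[ \frac{n_0!}{(t!)^n\,n^{n_0}}\ge(e\sqrt t)^{-n}. \]
Now sum over $\cP$ and use $4Bnt\le(8Bt)^n$. The probability of failure is at most
\[ 2e^{Bn}\cdot(e\sqrt t)^n\cdot2Bnt\cdot e^{-\eta^2n_0/8}\le\exp\left(n\Big(5B+\tfrac32\ln t\Big)-\frac{\eta^2n_0}8\right). \]
Let $x=\eta^2t$, so that $x\ge300(B+\ln(1/\eta))\ge300$. Then
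\[ 5B+\tfrac32\ln t=5B+3\ln(1/\eta)+\tfrac32\ln x\le\frac x{60}+\frac x{32}\le\frac x{16}. \]
Since $nx=\eta^2n_0$, the theorem follows.
\end{proof}

\section{General Results}\label{sec:gen}

\subsection{Random $t$-wise folding}

Our main theorem gives matching lower and upper bounds on the radius.

\begin{theorem}\label{thm:radius}
Let $\cC_0\subseteq\F_q^{n_0}$ be a linear code with relative distance at least $\delta$ and erasure threshold $\theta$. Let $L\ge1$ be an integer, let $\eps>0$, and let $\cC$ be a random $t$-wise folding of $\cC_0$, of length $n=n_0/t$. Each of the following holds with probability at least $1-e^{-\eps^2\delta^2n_0/64}$.
\begin{enumerate}
\item If $\eps<\theta$ and $t\ge t_0(L+1,\eps,\delta)$, then $\cC$ is $\left(\frac L{L+1}(\theta-\eps),\,L\right)$-average-radius list-decodable.
\item If $\eps\le1-\theta$ and $n_0\ge t_0(L+1,\eps,\delta)$, then $\cC$ is not $\left(\frac L{L+1}(\theta+\eps+\frac2n),\,L\right)$-list-decodable. Here $t$ is arbitrary.
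\end{enumerate}
\end{theorem}

We begin by turning agreements into patterns. Let $v_0=0$, and let $v_1,\dots,v_b$ be the standard basis of $\F_q^b$. For $A\subseteq\{0,\dots,b\}$ put
\[ D(A)=\mathrm{span}\{v_a-v_{a'}:a,a'\in A\},\qquad V(A)=D(A)^\perp . \]
Given sets $A_1,\dots,A_n$, define the \emph{weight} of a set $\Lambda$ of indices by
\[ w(\Lambda)=\sum_{j=1}^n\big(|A_j\cap\Lambda|-1\big)_+ . \]

\begin{lemma}\label{lem:flag}
Let $\Lambda=\{0,\dots,b\}$ with $b\ge1$, and let $A_1,\dots,A_n\subseteq\Lambda$. Suppose that $w(\Lambda)\ge(1-p)nb$, and that $w(\Lambda')\le(1-p)n(|\Lambda'|-1)$ for every nonempty proper subset $\Lambda'\subset\Lambda$. Then the pattern $(V(A_1),\dots,V(A_n))$ is $p$-thin.
\end{lemma}

\begin{proof}
Let $U\subseteq\F_q^b$ have dimension $r\ge1$. Use a bar for images in the $r$-dimensional space $\F_q^b/U^\perp$. Since $U\cap V(A)=(U^\perp+D(A))^\perp$, we have
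\begin{equation}\label{eq:perp}
\dim(U\cap V(A))=r-\dim\overline{D(A)}.
\end{equation}
The points $\bar v_0,\dots,\bar v_b$ affinely span the quotient. Choose an affine basis among them. Let $F_s$ be the affine span of its first $s+1$ points, and let $F_{-1}=\emptyset$. The sets
\[ \Lambda_s=\{a:\bar v_a\in F_s\setminus F_{s-1}\},\qquad s=0,\dots,r, \]
partition $\Lambda$ into $r+1\ge2$ nonempty parts.

Suppose that $A_j$ meets $m_j$ of these parts. Points taken from different parts are affinely independent, so $\dim\overline{D(A_j)}\ge(m_j-1)_+$. Also
\[ (m_j-1)_+=(|A_j|-1)_+-\sum_{s=0}^r(|A_j\cap\Lambda_s|-1)_+ . \]
Summing over $j$ gives
\[ \sum_j\dim\overline{D(A_j)}\ge w(\Lambda)-\sum_sw(\Lambda_s)\ge(1-p)n\Big(b-\sum_s(|\Lambda_s|-1)\Big)=(1-p)nr. \]
By~\eqref{eq:perp}, $\sum_j\dim(U\cap V(A_j))\le pnr$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}, item 1]
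Let $p=\theta-\eps$. Let $\cP$ consist of all $p$-thin patterns of the form $(V(A_1),\dots,V(A_n))$, where $1\le b\le L$ and $A_j\subseteq\{0,\dots,b\}$. Then
\[ |\cP|\le\sum_{b=1}^L2^{(b+1)n}\le2e^{(L+1)n}, \]
regardless of the field. By Theorem~\ref{thm:transfer} with $B=L+1$, we may assume that no pattern in $\cP$ has a nonzero solution.

Suppose that distinct codewords $c^0,\dots,c^L\in\cC$ have average relative distance at most $\frac L{L+1}p$ from a word $z$. Let $A_j=\{a:c^a_j=z_j\}$. Then $\sum_j|A_j|\ge(L+1)n-Lpn$, and hence
\[ w(\{0,\dots,L\})\ge(1-p)nL. \]
Choose an inclusion-minimal set $\Lambda$ with $|\Lambda|\ge2$ and $w(\Lambda)\ge(1-p)n(|\Lambda|-1)$. Relabel so that $\Lambda=\{0,\dots,b\}$, and replace each $A_j$ by $A_j\cap\Lambda$. Singletons have weight zero, so minimality gives the hypotheses of Lemma~\ref{lem:flag}. Thus $(V(A_1),\dots,V(A_n))\in\cP$.

Let $X$ have columns $c^1-c^0,\dots,c^b-c^0$. Then $X\ne0$, and $X(v_a-v_{a'})=c^a-c^{a'}$. If $a,a'\in A_j$, this difference vanishes on block $j$. So every row of $X_j$ lies in $V(A_j)$, and $X$ is a nonzero solution. This is a contradiction.
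\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}, item 2]
Let $\eta=\eps\delta$ and $m=\lceil(\theta+\eps)n\rceil\le n$. The union $T$ of the first $m$ blocks is a uniformly random set of size $mt\ge(\theta+\eps)n_0$. By Hoeffding's inequality, $|E_{\theta+\eps/2}|\le mt$ except with probability $e^{-\eps^2n_0/2}$. We can couple the two sets so that $E_{\theta+\eps/2}\subseteq T$ whenever this holds. By Lemma~\ref{lem:sharp}(b), applied with $\eps/2$, we get
\[ \kappa(T)>\eta n_0/8\ge L \]
except with probability $e^{-\eps^2n_0/2}+e^{-\eta^2n_0/32}\le e^{-\eta^2n_0/64}$.

In that case there are $L+1$ distinct codewords that vanish outside the first $m$ blocks. Divide these blocks into $L+1$ groups, each of size at least $\lfloor m/(L+1)\rfloor$. Let $z$ agree with the $a$th codeword on the $a$th group, and let $z$ be zero outside $T$. Each of the codewords differs from $z$ in at most
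\[ m-\left\lfloor\frac m{L+1}\right\rfloor\le\frac L{L+1}(m+1)\le\frac L{L+1}\big((\theta+\eps)n+2\big) \]
blocks.
\end{proof}

\subsection{Subspace designs}

For an $\F_q$-subspace $W$ of the folded code, write $W_j=\{c\in W:c_j=0\}$.

\begin{definition}
The folded code $\cC$ is a \emph{$(d,\tau)$-subspace design code} if every nonzero subspace $W\subseteq\cC$ of dimension at most $d$ satisfies
\[ \sum_{j=1}^n\dim W_j<\tau n\dim W. \]
\end{definition}

\begin{theorem}\label{thm:design}
Let $0<\eps<\theta$, $d\ge1$ and $t\ge t_0(d^2\log_2q,\eps,\delta)$. With probability at least $1-e^{-\eps^2\delta^2n_0/16}$, a random $t$-wise folding of $\cC_0$ is a $(d,1-\theta+\eps)$-subspace design code.
\end{theorem}

\begin{proof}
Let $p=\theta-\eps$. The space $\F_q^b$ has at most $q^{b^2}$ subspaces, so there are at most $2q^{d^2n}$ patterns of width at most $d$. By Theorem~\ref{thm:transfer}, we may assume that none of the $p$-thin ones has a nonzero solution.

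Suppose that $W$ violates the design inequality, and choose it with the least possible dimension $b\ge1$. Let the columns of $X$ be a basis of $W$, and use this basis to identify $W$ with $\F_q^b$. The row space of $X_j$ is then $V_j=W_j^\perp$, and $X$ is a nonzero solution of $(V_1,\dots,V_n)$. It remains to show that this pattern is $p$-thin.

For a nonzero subspace $U\subseteq\F_q^b$,
\[ \dim(U\cap V_j)=b-\dim(U^\perp+W_j)=\dim U-\dim W_j+\dim(U^\perp\cap W_j). \]
The space $U^\perp$ is a proper subspace of $W$. By minimality, $\sum_j\dim(U^\perp\cap W_j)\le(1-p)n(b-\dim U)$. By the choice of $W$, $\sum_j\dim W_j\ge(1-p)nb$. Therefore $\sum_j\dim(U\cap V_j)\le pn\dim U$.
\end{proof}

The parameter $1-\theta$ is optimal. For large $n_0$, the proof of item~2 of Theorem~\ref{thm:radius} finds a $d$-dimensional subspace that vanishes on at least $(1-\theta-\eps)n-1$ blocks.

\subsection{Random $t$-wise mixing}

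For a matrix $Y$ over $\F_q$, let $H(Y)$ be the entropy, to base $q$, of a uniformly random row of $Y$. Call a linear code \emph{$(d,\beta)$-spread} if $H(Y)\ge\beta b$ whenever the columns of $Y$ are $b\le d$ linearly independent codewords. This property governs the local behavior of random linear codes of rate about $1-\beta$~\cite{MRRSW}.

\begin{theorem}\label{thm:mix}
Let $0<\eps<\theta/2$, $d\ge1$, $t\ge t_0(d^2\log_2q,\eps,\delta)$ and $n\ge2/\eps$. A random $t$-wise mixing of $\cC_0$ is $(d,\theta-2\eps)$-spread with probability at least
\[ 1-e^{-\eps^2\delta^2n_0/16}-2(n_0+1)^{q^d}q^{-\eps n_0/4}. \]
\end{theorem}

The proof needs a count of the solutions of an arbitrary pattern. For an integer $m\ge0$ put
\[ \Phi_{\mathbf V}(U)=\sum_{j=1}^n\dim(U\cap V_j)-m\dim U. \]

\begin{lemma}\label{lem:count}
Let $\cC$ be a $(d,\tau)$-subspace design code, and let $0\le m\le(1-\tau)n$ be an integer. Every pattern $\mathbf V$ of width at most $d$ satisfies
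\[ \dim\Sol(\cC,\mathbf V)\le t\cdot\max_U\Phi_{\mathbf V}(U). \]
\end{lemma}

\begin{proof}
The maximum $M$ is a nonnegative integer, since $\Phi_{\mathbf V}(\{0\})=0$. We use induction on $M$.

Suppose that $X$ is a nonzero solution, with row space $U$ and column space $W$. The row space of $X_j$ lies in $U\cap V_j$ and has dimension $\dim W-\dim W_j$. By the design property,
\[ \sum_j\dim(U\cap V_j)>(1-\tau)n\dim W\ge m\dim U. \]
So $M>0$. This settles the case $M=0$.

Now let $M>0$. For all subspaces $U$ and $U'$,
\[ \Phi_{\mathbf V}(U+U')+\Phi_{\mathbf V}(U\cap U')\ge\Phi_{\mathbf V}(U)+\Phi_{\mathbf V}(U'), \]
because $(U+U')\cap V_j\supseteq(U\cap V_j)+(U'\cap V_j)$. Hence the maximizers are closed under intersection, and there is a smallest one, $U_0$. Since $\Phi_{\mathbf V}(U_0)>0$, some $U_0\cap V_j$ contains a vector $v\ne0$.

Replace $V_j$ by a hyperplane of $V_j$ that misses $v$. Every maximizer contains $v$, so its value falls by one. Every other subspace had value at most $M-1$, and no value rises. Thus the new maximum is $M-1$. We have imposed one linear equation on each of $t$ rows, so the dimension of the solution space has fallen by at most $t$. The induction hypothesis finishes the proof.
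\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Fix a folding $\cC$ for which the conclusion of Theorem~\ref{thm:design} holds. Let $\beta=\theta-2\eps$ and $m=\lfloor(\theta-\eps)n\rfloor$. Since $n\ge2/\eps$,
\begin{equation}\label{eq:slack}
\beta n_0-tm\le-\eps n_0/2.
\end{equation}

For a subspace $U\subseteq\F_q^b$, let $Y/U$ be the result of reducing every row of $Y$ modulo $U$. Call a nonzero $n_0\times b$ matrix $Y$ \emph{critical} if
\[ H(Y)-H(Y/U)<\beta\dim U\qquad\text{for every nonzero subspace }U\subseteq\F_q^b. \]
Suppose that $\cC'$ is not $(d,\beta)$-spread, and take a violating matrix $Y$ with the fewest columns. In a basis of $\F_q^b/U$, the columns of $Y/U$ are $b-\dim U$ independent codewords. So $H(Y/U)\ge\beta(b-\dim U)$ for $U\ne\{0\}$, and $Y$ is critical. It therefore suffices to bound the expected number of critical matrices, of width at most $d$, whose columns lie in $\cC'$.

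Fix a pattern $\mathbf V$ of width $b\le d$, and consider the critical $Y$ for which the row space of $Y_j$ is exactly $V_j$ for every $j$. Write $r_j=\dim V_j$. The matrices $M_j^{-1}Y_j$ are independent, and each is uniform among the $t\times b$ matrices with row space $V_j$. There are $\prod_{i<r_j}(q^t-q^i)\ge q^{tr_j}/4$ such matrices.

If $\Sol(\cC,\mathbf V)=\{0\}$, then no such $Y$ has its columns in $\cC'$. Otherwise let $U$ maximize $\Phi_{\mathbf V}$, and write $u_j=\dim(U\cap V_j)$. By Lemma~\ref{lem:count}, $U\ne\{0\}$ and
\begin{equation}\label{eq:prob}
\PR{\text{the columns of $Y$ lie in $\cC'$}}\le4^nq^{\,t\Phi_{\mathbf V}(U)-t\sum_jr_j}=4^nq^{-t\sum_j(r_j-u_j)-tm\dim U}.
\end{equation}

Next we count these matrices $Y$. The rows of $Y/U$ in block $j$ lie in a space of dimension $r_j-u_j$. So there are at most $q^{t\sum_j(r_j-u_j)}$ choices for $Y/U$. There are at most $(n_0+1)^{q^d}$ choices for the empirical distribution of the rows of $Y$. Given both, the number of choices for $Y$ is a product of multinomial coefficients, one for each coset of $U$. By the entropy bound on multinomial coefficients, this product is at most
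\[ q^{n_0(H(Y)-H(Y/U))}\le q^{\beta n_0\dim U}. \]
Multiply these counts by~\eqref{eq:prob} and use~\eqref{eq:slack}. The pattern $\mathbf V$ contributes at most $4^n(n_0+1)^{q^d}q^{-\eps n_0/2}$ to the expectation.

There are at most $2q^{d^2n}$ patterns. Since $t\ge4(d^2+2)/\eps$, we have $4^nq^{d^2n}\le q^{\eps n_0/4}$. The expectation is thus at most $2(n_0+1)^{q^d}q^{-\eps n_0/4}$.
\end{proof}

\section{Applications}\label{sec:app}

Theorem~\ref{thm:design} answers Question~\ref{q:design}. We now return to Questions~\ref{q:radius} and~\ref{q:small}.

\subsection{Which codes fold to capacity}

\begin{cor}\label{cor:iff}
Consider linear codes of growing length, over arbitrary finite fields, with rate tending to $R\in(0,1)$ and relative distance at least $\delta>0$. The following are equivalent.
\begin{enumerate}
\item The erasure thresholds tend to $1-R$.
\item For all $L$ and $\eps>0$ there is a constant $t$ such that a random $t$-wise folding is $\left(\frac L{L+1}(1-R)-\eps,L\right)$-average-radius list-decodable with probability $1-o(1)$.
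\item For all $\eps>0$ there are constants $t$ and $L$ such that a random $t$-wise folding is $(1-R-\eps,L)$-list-decodable with probability $1-o(1)$.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement implies the second by item~1 of Theorem~\ref{thm:radius}. The second implies the third on taking $L$ large. If the first fails, then by Lemma~\ref{lem:sharp}(c) there is an $\eps>0$ with $\theta\le1-R-3\eps$ along a subsequence. Item~2 of Theorem~\ref{thm:radius} shows that the third statement fails for this $\eps$, whatever the constants $t$ and $L$.
\end{proof}

Theorem~\ref{thm:radius} does not require $\delta$ to be constant. For instance, binary BCH codes of constant rate achieve erasure capacity under block-MAP decoding~\cite{KKMPSU} and have $\delta=\Omega(1/\log n_0)$. Random blocks of polylogarithmic size therefore bring them within $\eps$ of~\eqref{eq:gsb}.

\subsection{Folding when only the rate and distance are known}

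\begin{cor}\label{cor:rd}
There is an absolute constant $C$ with the following property. Let $\cC_0$ be a linear code of rate $R$ and relative distance at least $\delta$, and let $0<\eps<\delta/(R+\delta)$. If $t\ge C\eps^{-3}\delta^{-2}\ln(2/\delta)$, then a random $t$-wise folding of $\cC_0$ is
\[ \left(\frac{\delta}{R+\delta}-\eps,\ \left\lceil\frac3\eps\right\rceil\right)\text{-average-radius list-decodable} \]
with probability $1-e^{-\Omega(\eps^2\delta^2n_0)}$.
\end{cor}

\begin{proof}
Since $n_0\ge t$, we have $1/(\delta n_0)\le\eps/3$. Lemma~\ref{lem:sharp}(c) gives $\theta\ge\delta/(R+\delta)-\eps/3$. Apply item~1 of Theorem~\ref{thm:radius} with $\eps/3$ and $L=\lceil3/\eps\rceil$. The resulting radius is at least $\theta-2\eps/3$.
\end{proof}

If $R\le\delta\eps$, the radius is at least $1-2\eps$. This is the rate asked for in Question~2 of~\cite{RW15}. If $\delta\ge1-R-\gamma$, the radius is at least $1-R-\gamma-\eps-o(1)$. This covers Reed--Solomon codes in every characteristic and on every evaluation set. It also covers algebraic-geometry codes, with no need for an automorphism of the curve.

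The function $\delta/(R+\delta)$ cannot be improved. Take a Reed--Solomon code of dimension $Rn_0$ and length $(R+\delta)n_0$, and pad it with zeros to length $n_0$. Lemma~\ref{lem:sharp}(c), applied before padding, gives $\theta=\delta/(R+\delta)+o(1)$. Item~2 of Theorem~\ref{thm:radius} then gives the matching upper bound.

Linearity is also needed. Folding never lowers the relative distance, so the Johnson radius $1-\sqrt{1-\delta}$ is always available. Over unrestricted alphabets, nothing more can be guaranteed for general codes, even at vanishing rate.

\begin{proposition}\label{prop:nonlinear}
Let $0<\delta<1$ and $1-\sqrt{1-\delta}<\rho<1$. There is a $\gamma>0$ such that the following holds for every $t$ and all large $n$. Some code of length $nt$, relative distance at least $\delta$ and rate at most $1/(nt)$ has at least $2^{\gamma n}$ codewords in a ball of radius $\rho$ after \emph{every} $t$-wise folding.
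\end{proposition}

\begin{proof}
Choose $\alpha$ with $1-\rho<\alpha<\sqrt{1-\delta}$. Draw $N=\lceil2^{\gamma n}\rceil$ independent subsets $S_a\subseteq[n]$, each containing every element independently with probability $\alpha$. For small $\gamma$, Hoeffding's inequality and a union bound give a choice with $|S_a|\ge(1-\rho)n$ for all $a$, and $|S_a\cap S_{a'}|\le(1-\delta)n$ for all $a\ne a'$.

Let $\Pi$ be the set of all foldings, and take the alphabet $\Pi\sqcup(\Pi\times[N])$. For each $\pi\in\Pi$ and $a\in[N]$ define a codeword. Its $i$th symbol is $\pi$ if $\pi(i)\in S_a$, and is $(\pi,a)$ otherwise. Codewords with different $\pi$ agree nowhere. Distinct codewords with the same $\pi$ agree in at most $(1-\delta)nt$ coordinates. There are fewer codewords than symbols, so the rate is at most $1/(nt)$. After folding by $\pi$, the $N$ codewords indexed by $\pi$ lie within distance $\rho$ of the constant word $(\pi,\dots,\pi)$.
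\end{proof}

\subsection{Capacity over the original alphabet}

A spread code contains only those small configurations that a random linear code also contains. The next lemma makes this precise. It is the second-moment argument of~\cite{MRRSW}, and we include the proof in Appendix~\ref{app:second}.

\begin{lemma}\label{lem:second}
Fix $q$, $d$ and $\gamma>0$. Let $\cC'\subseteq\F_q^{n_0}$ be $(d,\beta)$-spread with $\beta>\gamma$, and let $Y$ be a matrix whose columns are at most $d$ codewords of $\cC'$. Let $\mathcal K$ be the kernel of a uniformly random $\lfloor(\beta-\gamma)n_0\rfloor\times n_0$ matrix over $\F_q$. With probability $1-o(1)$, uniformly in $\cC'$, $\beta$ and $Y$, some row permutation of $Y$ has all its columns in $\mathcal K$.
\end{lemma}

We combine it with the following theorem.

\begin{theorem}[Guruswami, H{\aa}stad and Kopparty~\cite{GHK}]\label{thm:ghk}
For every prime power $q$ and every $\rho\in(0,1-1/q)$ there is a constant $C_{\rho,q}$ such that the following holds for every $\gamma>0$. A uniformly random linear code over $\F_q$ of rate at most $1-H_q(\rho)-\gamma$ is $(\rho,C_{\rho,q}/\gamma)$-list-decodable with probability $1-o(1)$.
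\end{theorem}

\begin{cor}\label{cor:small}
Fix $q$, $\rho\in(0,1-1/q)$ and $\delta>0$. There is a constant $C$ such that the following holds for every fixed $\eps>0$ and every fixed $t\ge C\eps^{-4}$. Let $\cC_0\subseteq\F_q^{n_0}$ be a linear code with relative distance at least $\delta$ and $\theta\ge H_q(\rho)+\eps$. With probability $1-o(1)$ as $n_0\to\infty$, a random $t$-wise mixing of $\cC_0$ has relative distance greater than $\rho$ and is $(\rho,C/\eps)$-list-decodable.
\end{cor}

\begin{proof}
Let $\gamma=\eps/5$, $L=\lfloor C_{\rho,q}/\gamma\rfloor$ and $\beta=\theta-2\gamma$. Then $\beta\ge H_q(\rho)+3\gamma$. By Theorem~\ref{thm:mix}, the mixed code $\cC'$ is $(L+1,\beta)$-spread with probability $1-o(1)$. Fix such a code.

A word of relative weight at most $\rho$ has entropy at most $H_q(\rho)<\beta$. So $\cC'$ contains no nonzero word of that weight.

Suppose that the columns of $Y$ are $L+1$ distinct codewords in a ball of radius $\rho$. Every row permutation of $Y$ again has distinct columns in such a ball. By Lemma~\ref{lem:second}, the code $\mathcal K$ then fails to be $(\rho,L)$-list-decodable with probability $1-o(1)$. But with probability $1-o(1)$ the matrix defining $\mathcal K$ has full rank. In that case $\mathcal K$ is a uniformly random linear code, and for large $n_0$ its rate is at most $1-H_q(\rho)-\gamma$. This contradicts Theorem~\ref{thm:ghk}.
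\end{proof}

If $\cC_0$ achieves erasure capacity, the hypothesis holds at rate $1-H_q(\rho)-2\eps$. The mixed code then approaches both the Gilbert--Varshamov bound and list-decoding capacity over $\F_q$. Mixing adds only $O(tn_0)$ field operations to the encoder, so linear-time encoding is preserved.

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Can a random folding of a Reed--Solomon code in characteristic two be list decoded up to capacity in polynomial time? A decoder for every $\cC_0$ seems unlikely, since $\cC_0$ may itself be a random linear code.
\item What is the least folding parameter? For constant distance we use $t=O(\eps^{-3})$ to come within $\eps$ of capacity. Over a fixed field, $t=\Omega(1/\eps)$ is necessary.
\item The block size in Theorem~\ref{thm:radius} does not depend on the field. Can the factor $\log q$ be removed from Theorem~\ref{thm:design} as well?
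\item Given a generator matrix of $\cC_0$, can a good folding be found in deterministic polynomial time?
\end{enumerate}

\appendix

\section{The erasure threshold}\label{app:erasure}

We prove Lemma~\ref{lem:sharp}. Let $D=\lceil\delta n_0\rceil$, so that every nonzero codeword has weight at least $D$. Let $K(p)=\EE\,\kappa(E_p)$. Adding one element to $E$ changes $\kappa(E)$ by $0$ or $1$. The bounded differences inequality~\cite{McD} therefore gives, for $x\ge0$,
\begin{equation}\label{eq:mcd}
\PR{\kappa(E_p)\ge K(p)+x}\le e^{-2x^2/n_0},\qquad\PR{\kappa(E_p)\le K(p)-x}\le e^{-2x^2/n_0}.
\end{equation}
We also use the fact that if the mean of a binomial distribution is an integer, then it is a median~\cite{KB}.

\begin{lemma}\label{lem:restore}
Let $u\ge1$ be an integer and suppose that $\kappa(E)\le u$. Obtain $E'$ from $E$ by deleting each element independently with probability $\gamma$. Then
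\[ \PR{\kappa(E')>0}\le\PR{\Bin(u+D-1,\gamma)<u}. \]
\end{lemma}

\begin{proof}
We reveal the fate of the elements one at a time. Let $F$ be $E$ minus the elements known so far to be deleted. Continue as long as $\kappa(F)>0$ and fewer than $D$ revealed elements have been kept. At each step, take a nonzero codeword supported in $F$. Its support has at least $D$ elements, so one of them is unrevealed, and we reveal it. If it is deleted, $\kappa(F)$ falls by one.

If $\kappa(E')>0$, the process must stop with $D$ elements kept and at most $u-1$ deleted. The process uses at most $u+D-1$ coins. Extend them to exactly that many by adding independent coins. The extended sequence still has at least $D$ outcomes ``keep'', and so it has fewer than $u$ outcomes ``delete''.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sharp}]
(a) We have $\PR{\kappa(E_\theta)=0}=1/2$. So~\eqref{eq:mcd} gives $K(\theta)\le\sqrt{n_0}\le\eta n_0/4$. Applying~\eqref{eq:mcd} again,
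\[ \kappa(E_\theta)\le u:=\lfloor\eta n_0/2\rfloor \]
except with probability $e^{-\eta^2n_0/8}$. Note that $u\ge1$. Delete each element of $E_\theta$ independently with probability $\eps$. The result is distributed as $E_{\theta(1-\eps)}$. The variable $\Bin(u+D-1,\eps)$ has mean at least $\eta n_0\ge2u$. By the Chernoff bound, it is less than $u$ with probability at most $e^{-\eta n_0/8}$. Lemma~\ref{lem:restore} now gives
\[ P(\theta-\eps)\le P(\theta(1-\eps))\le e^{-\eta^2n_0/8}+e^{-\eta n_0/8}\le2e^{-\eta^2n_0/8}. \]

(b) Differentiating with respect to $p$ gives
\[ K'(p)=\sum_{i=1}^{n_0}\EE\big[\kappa(E_p\cup\{i\})-\kappa(E_p\setminus\{i\})\big]. \]
Each difference is nonnegative. If $E_p$ supports a nonzero codeword, the difference equals one for every $i$ in the support of that codeword. Hence $K'(p)\ge\delta n_0P(p)$, which is at least $\delta n_0/2$ for $p\ge\theta$. It follows that $K(\theta+\eps)\ge\eta n_0/2$. Now apply~\eqref{eq:mcd} with $x=\eta n_0/4$.

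(c) Let $k=Rn_0$. Apply Lemma~\ref{lem:restore} with $E=[n_0]$, $u=k$ and $\gamma=k/(k+D-1)$. The binomial distribution has mean $k$, so $P(1-\gamma)\le1/2$. Thus
\[ \theta\ge\frac{D-1}{k+D-1}\ge\frac{D}{k+D}-\frac1{k+D}\ge\frac\delta{R+\delta}-\frac1{\delta n_0}. \]
For the upper bound, every set of $n_0-k+1$ coordinates supports a nonzero codeword. For $p=(n_0-k+1)/n_0$, the set $E_p$ is at least this large with probability at least $1/2$. So $\theta\le p$.
\end{proof}

\section{Proof of Lemma~\ref{lem:second}}\label{app:second}

Row permutations preserve the linear relations among the columns. We may therefore assume that $Y$ has $b$ independent columns, where $1\le b\le d$. Let $r=\lfloor(\beta-\gamma)n_0\rfloor$. Let $\mathcal T$ be the set of matrices obtained by permuting the rows of $Y$, and let $N$ count the members of $\mathcal T$ whose columns lie in $\mathcal K$.

A fixed subspace of dimension $a$ lies in $\mathcal K$ with probability $q^{-ra}$. Hence
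\[ \frac{\EE N^2}{(\EE N)^2}=\EE\,q^{\,r\cdot s(Y',Y'')}, \]
where $Y'$ and $Y''$ are independent and uniform in $\mathcal T$, and $s(Y',Y'')$ is the dimension of the intersection of their column spaces.

If $s(Y',Y'')=s\ge1$, then $Y'A'=Y''A''$ for some $b\times s$ matrices $A',A''$ of rank $s$. There are at most $q^{2d^2}$ such pairs. For fixed $A'$, the matrix $Y'A'$ is uniform among the row permutations of $YA'$. The columns of $YA'$ are $s$ independent codewords of $\cC'$, so $H(YA')\ge\beta s$. By the standard lower bound on multinomial coefficients, $YA'$ has at least $(n_0+1)^{-q^d}q^{\beta sn_0}$ distinct row permutations. Therefore
\[ \frac{\EE N^2}{(\EE N)^2}\le1+\sum_{s=1}^bq^{2d^2}(n_0+1)^{q^d}q^{(r-\beta n_0)s}\le1+d\,q^{2d^2}(n_0+1)^{q^d}q^{-\gamma n_0}=1+o(1). \]
By Cauchy--Schwarz, $\PR{N>0}\ge(\EE N)^2/\EE N^2=1-o(1)$. \qed

\end{document}
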